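\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{main}{Main Theorem}
\newtheorem*{theoremsn}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\bk}{\mathbf k}
\newcommand{\bl}{\mathbf l}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfc}{\mathsf c}

\begin{document}

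\title[Random products of coupled standard maps]{Stable mixing and Lyapunov exponents for random products of coupled standard maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study partially hyperbolic skew products over a hyperbolic toral automorphism whose fiber dynamics is a network of $d$ standard maps with large parameter $r$. The number $d$ is arbitrary, and the interaction may be as strong as $r$. We prove that every $\mathcal C^2$ nearby diffeomorphism, conservative or not, has a unique physical measure, which has full basin and is exponentially mixing. In particular, Carrasco's random products of standard maps are stably Bernoulli in every dimension. For connected networks with non-resonant forcing we also show that, robustly, $d$ center exponents equal $\log r+O(1)$ and the other $d$ equal $-\log r+O(1)$.
\end{abstract}

\maketitle
\tableofcontents

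\section{Introduction}

Consider a $\mathcal C^2$ diffeomorphism $g$ of a closed manifold $M$ and an ergodic invariant probability $\mu$. We are interested in the following three properties.

\begin{definition}
The system $(g,\mu)$ is non-uniformly hyperbolic (NUH) if none of its Lyapunov exponents vanishes. It is exponentially mixing if correlations of Lipschitz functions decay exponentially. The measure $\mu$ is physical if its basin, the set of $p$ with $\frac1n\sum_{i<n}\delta_{g^ip}\to\mu$, has positive volume.
\end{definition}

These properties are hard to verify when the tangent dynamics can exchange expanded and contracted directions. The model case is the standard family
\[
s_r(x,y)=(2x-y+r\sin x,\,x),\qquad (x,y)\in\T^2,\quad \T=\R/2\pi\Z .
\]
Positivity of its metric entropy for large $r$ was obtained only recently, in the preprints \cite{OAI,Sli}. Hyperbolicity almost everywhere and ergodicity fail for many large $r$, because of elliptic islands \cite{Dua}.

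Berger and Carrasco \cite{BC} forced $s_r$ with a fast hyperbolic automorphism of $\T^2$ and obtained a robustly NUH diffeomorphism. Carrasco \cite{Car} extended their method to fiber maps that are products of $d$ surface maps. His main theorem provides $d$ positive center exponents for every conservative perturbation.

To describe the examples, fix a hyperbolic $A\in SL(2,\Z)$, a vector $v\in\Z^d$ and a symmetric matrix $\tau=(\tau_{ij})$. Let $P:\T^2\to\T$ be the first coordinate. On $\T^2\times\T^d\times\T^d$ define $g_{r,\tau}(z,x,y)=(A^{[2r]}z,x',x)$, where
\begin{equation}\label{network}
x_i'=2x_i-y_i+r\sin x_i+\sum_{j}\tau_{ij}\sin(x_j-x_i)+v_i\,P(A^{[r]}z).
\end{equation}

\begin{theoremsn}[Carrasco \cite{Car}]
Let $v=(1,\dots,1)$ and let $r$ be large. For every conservative diffeomorphism $\mathcal C^2$ close to $g_{r,0}$, all Lyapunov exponents exceed $\frac35\log r$ in absolute value, almost everywhere.
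\end{theoremsn}

Interaction between the oscillators enters this theorem only as a perturbation of unspecified size, and ergodicity is left open. Much more is now known for $d=1$. Obata proved that the Berger--Carrasco map is stably Bernoulli \cite{Ob}. Carrasco, Obata, Saghin and Yang \cite{COSY} showed that all its perturbations have an exponentially mixing physical measure with full basin. Their general theory requires a two-dimensional center, and so does Cooper's criterion for stable ergodicity \cite{Coo}.

The purpose of this article is to remove both the product structure and the restriction on the dimension. Here is what our results give for \eqref{network}. We write $\chi_1\ge\dots\ge\chi_{2d}$ for the center exponents.

\begin{theorem}\label{thm.network}
Fix $d$, $A$, an integer $B\geq1$ and a vector $v$ with odd entries. There are $r_0,C>0$ such that, if $r\ge r_0$ and $|\tau_{ij}|\le Br$, then every $g$ in some $\mathcal C^2$ neighborhood of $g_{r,\tau}$ has the following properties.
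\begin{enumerate}
\item[(a)] It has a physical measure $\mu_g$ with full basin, which is exponentially mixing and satisfies $|\chi_1-\log r|\le C$. If $g$ is conservative, then $\mu_g$ is the volume and $g$ is Bernoulli.
\item[(b)] Suppose also that $v_i=(2d+1)^{i-1}$ and that the graph on $\{1,\dots,d\}$ with edges $\{ij:|\tau_{ij}|\ge r^{-B}\}$ is connected. Then $(g,\mu_g)$ is NUH, and
\[
|\chi_i-\log r|\le C,\qquad |\chi_{d+i}+\log r|\le C\qquad(1\le i\le d).
\]
\end{enumerate}
\end{theorem}

The case $d=2$ contains the Froeschl\'e maps, in which the interaction term is $\tau\sin(x_1+x_2)$ in both equations. They are treated in \cite{Car} for $\tau\le\tau_0(r)$ small.

\begin{corollary}\label{cor.froeschle}
Let $r$ be large and $|\tau|\le Br$. The skew product with Froeschl\'e fiber and $v=(1,1)$ is $\mathcal C^2$ stably Bernoulli. The same holds for $v=(1,5)$, and in this case, if $|\tau|\geq r^{-B}$, its four center exponents are robustly equal to $\pm\log r+O(1)$.
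\end{corollary}

\section{Statement of the Main Result}

\subsection{Standard-like maps in higher dimension}

Fix $d\ge1$, $v\in\Z^d\setminus\{0\}$, a hyperbolic matrix $A\in SL(2,\Z)$ and an integer $B\ge1$.

\smallskip
\noindent\textbf{Notation.} The letters $c,C$ and the symbol $O(\cdot)$ refer to positive constants that depend only on $(d,v,A,B)$. The parameter $r$ is always large in terms of these data. Tori carry their normalized Lebesgue measure. A linear map and its action on multivectors are denoted by the same letter.
\smallskip

Let $\psi:\T^d\to\R^d$ be a trigonometric polynomial of degree at most $B$ in each variable, with $\|\psi\|_\infty\le B$. It may depend on $r$. On $N=\T^d\times\T^d$ consider the conservative diffeomorphism
\[
S(x,y)=(2x-y+r\psi(x),\,x),\qquad
T(x):=d_{(x,y)}S=\begin{pmatrix}2I+r\,d_x\psi&-I\\ I&0\end{pmatrix}.
\]
The first and second derivatives of $S^{\pm1}$ are bounded by $Cr$. We use two hypotheses. The second depends on an integer $1\le k\le d$.

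\smallskip
\noindent\textbf{S-1.} For every $x\in\T^d$ and every unit vector $\xi\in\R^d$, the curve $t\mapsto (d_{x+tv}\psi)^{\top}\xi$ has diameter at least $1/B$.

\smallskip
\noindent\textbf{S-2($k$).} There is a norm $\|\cdot\|_*$ on $\Lambda^k\R^{2d}$, with $r^{-B}\|\cdot\|\le\|\cdot\|_*\le r^B\|\cdot\|$, such that for every $x$ and every decomposable $k$-vector $\eta$,
\[
\max_{t\in\T}\|T(x+tv)\eta\|_*\ge B^{-1}r^k\|\eta\|_* .
\]

No product structure, symplectic form or invariant cone field is assumed.

\subsection{Partially hyperbolic skew products}

Put $\bar v=(v,0)$ and $M=\T^2\times N$. For integers $\ell>m>0$ define
\[
f(z,w)=\big(A^{\ell}z,\;S(w)+P(A^mz)\,\bar v\big).
\]
The derivative of $f$ is block triangular, with diagonal blocks $A^\ell$ and $T$. When the spectral radius of $A^\ell$ exceeds $\sup\|T^{\pm1}\|$, the map $f$ is therefore partially hyperbolic with center $TN$. Nearby diffeomorphisms are partially hyperbolic too. Their center exponents $\chi_1\ge\dots\ge\chi_{2d}$ are all the exponents except the largest and the smallest. We write $C_f$ for constants that may depend on $f$.

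\begin{main}
There are $r_0,K,c,C>0$, depending only on $(d,v,A,B)$, with the following property. Suppose that $r\ge r_0$, that $\min\{m,\ell-m\}\ge K\log r$, and that \textbf{S-1} holds. Then $f$ has a neighborhood $\mathcal U$ in $\mathrm{Diff}^2(M)$ such that for every $g\in\mathcal U$:
\begin{enumerate}
\item[(a)] There is an invariant probability $\mu_g$ whose basin has full Lebesgue measure. For Lipschitz functions $\phi,\tilde\phi$ and $n\ge0$,
\[
\Big|\int \tilde\phi\cdot\phi\circ g^n\,d\mu_g-\int\tilde\phi\,d\mu_g\int\phi\,d\mu_g\Big|\le C_f\,r^{-cn}\|\phi\|_{\Lip}\|\tilde\phi\|_{\Lip}.
\]
If $g$ preserves a smooth probability, then that measure is $\mu_g$ and $(g,\mu_g)$ is Bernoulli.
\item[(b)] If \textbf{S-2($k$)} holds, the center exponents of $\mu_g$ satisfy $|\chi_i-\log r|\le C$ for $i\le k$. If $k=d$, then also $|\chi_i+\log r|\le C$ for $i>d$.
\end{enumerate}
\end{main}

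\begin{remark}\label{rem.scope}
This statement does not formally contain the main theorem of \cite{Car}, which we do not use. The factors there are described by cone conditions rather than by a formula. Moreover, \textbf{S-2($d$)} fails for an uncoupled product with $d\ge2$, because the $d$-planes containing the first factor form an invariant family. For perturbations of $g_{r,0}$ we obtain all of (a), but only the case $k=1$ of (b). For $g_{r,0}$ itself, the case $d=1$ applied to each factor shows that all center exponents are $\pm\log r+O(1)$.
\end{remark}

Section \ref{sec.examples} verifies the hypotheses in examples and compares the method with earlier ones. Section \ref{sec.curves} represents $g$ by a Markov chain on curves labelled by points of $N$. Section \ref{sec.mixing} shows that the transition operator contracts a Sobolev seminorm in the label, which gives (a). Section \ref{sec.exponents} proves (b). Three elementary lemmas are left to the Appendix.

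\section{Applications and examples}\label{sec.examples}

In this section we say that a hypothesis \emph{holds} if it is satisfied for all large $r$, after replacing $B$ by a larger integer independent of $r$.

\begin{lemma}\label{lem.transversal}
Let $\psi$ range over a compact set of trigonometric polynomials of bounded degree. Suppose that for every such $\psi$, every $x$ and every $k$-plane $E\subset\R^{2d}$ there is $t$ with $E\cap\operatorname{graph}(d_{x+tv}\psi)=\{0\}$. Then \textbf{S-2($k$)} holds.
\end{lemma}

\begin{proof}
Set $L(X,Y)=(X,(Y-2X)/r)$, $\Pi_x(X,Y)=d_x\psi\,X-Y$ and $\|\eta\|_*=\|L\eta\|$. The first component of $LT(x)$ is $r\,\Pi_xL$, so $\|T(x)\eta\|_*\ge r^k\|\Pi_xL\eta\|$. By hypothesis $\max_t\|\Pi_{x+tv}\eta'\|>0$ for every unit decomposable $\eta'$. Compactness makes this bound uniform.
\end{proof}

\subsection{Networks of standard maps}

Consider
\[
\psi_i(x)=a_i\sin x_i+\sum_jb_{ij}\sin(x_j-x_i),\qquad B^{-1}\le|a_i|\le B,\quad b_{ij}=b_{ji},\quad |b_{ij}|\le B .
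\]
In terms of the canonical basis,
\begin{equation}\label{hessian}
d_x\psi=\sum_ia_i\cos x_i\;e_ie_i^\top-\sum_{i<j}b_{ij}\cos(x_i-x_j)\,(e_i-e_j)(e_i-e_j)^\top .
\end{equation}
Call $v$ \emph{non-resonant} if $\bk\mapsto\bk\cdot v$ is injective on $\{-d,\dots,d\}^d$.

\begin{proposition}\label{prop.network}
The following assertions are true uniformly in the coefficients.
\begin{enumerate}
\item If all $v_i$ are odd, then \textbf{S-1} and \textbf{S-2($1$)} hold.
\item If $v$ is non-resonant and the graph with edges $\{ij:|b_{ij}|\ge r^{-B}\}$ is connected, then \textbf{S-2($d$)} holds.
\end{enumerate}
\end{proposition}

\begin{proof}
If all $v_i$ are odd, then $d_{x+tv}\psi-d_{x+(t+\pi)v}\psi=2\operatorname{diag}(a_i\cos(x_i+tv_i))$. This gives \textbf{S-1}. Since $d\psi$ is symmetric, it also gives the hypothesis of Lemma \ref{lem.transversal} for $k=1$.

For (2), call a product $T(x^{(n)})\cdots T(x^{(1)})$ with arbitrary $x^{(i)}\in\T^d$ a \emph{word} of length $n\ge0$.

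\emph{Step 1: words are Zariski dense in $Sp(2d,\R)$.} Words are symplectic, and the Zariski closure of a semigroup of invertible matrices is a group. This group contains
\[
T(x)T(x')^{-1}=\begin{pmatrix}I&\Sigma\\0&I\end{pmatrix},\qquad
T(x)^{-1}T(x')=\begin{pmatrix}I&0\\ \Sigma&I\end{pmatrix},\qquad \Sigma=r(d_x\psi-d_{x'}\psi).
\]
By \eqref{hessian}, its Lie algebra contains the upper and lower nilpotent matrices with block $e_ie_i^\top$, and those with block $e_ie_j^\top+e_je_i^\top$ for each edge $ij$. Their brackets include $\operatorname{diag}(e_ie_j^\top,-e_je_i^\top)$ whenever $i=j$ or $ij$ is an edge. By connectedness these generate $\mathfrak{gl}_d$, which acts irreducibly on symmetric matrices. So the Lie algebra is $\mathfrak{sp}_{2d}$.

The span in $\operatorname{End}(\Lambda^d\R^{2d})$ of the words of length at most $n$ increases strictly with $n$ until it stabilizes. Hence for $n_0=\binom{2d}{d}^2$ it contains the action of every symplectic matrix.

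\emph{Step 2: every $d$-plane is expanded by a word of length $O(\log r)$.} The coefficient of $e^{idt}$ in $\det d_{(t,\dots,t)}\psi$ is $2^{-d}\prod a_i$. So there is $x_*$ with $|\det d_{x_*}\psi|\ge(2B)^{-d}$. All eigenvalues of $d_{x_*}\psi$ then have modulus at least $c$. Consequently $T(x_*)$ is hyperbolic, with unstable Jacobian at least $2\varrho$, where $\varrho=c\,r^d$. Let $\eta^-$ be a unit $d$-vector representing its stable space.

Let $\eta$ be a unit decomposable $d$-vector. The stable space is Lagrangian, and $Sp(2d,\R)$ is transitive on Lagrangian planes. So Lemma \ref{lem.lagrangian} and Step 1 give
\[
\max\{|\Gamma\eta\wedge\eta^-|:\ \Gamma\text{ a word of length at most }n_0\}>0 .
\]
For fixed $r$, minimize this continuous function over the compact set of allowed $(a_i),(b_{ij}),x_*,\eta$. View $\T$ as the unit circle. By the Tarski--Seidenberg theorem the minimum is a positive semialgebraic function of $r$, so it is at least $r^{-C}$.

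Take a maximizing word $\Gamma$, of length $i\le n_0$. For $n\geq n_0$,
\[
\|T(x_*)^{n-i}\Gamma\eta\|\ge|\Gamma\eta\wedge T(x_*)^{i-n}\eta^-|\ge(2\varrho)^{n-n_0}r^{-C}.
\]
Fix $n=O(\log r)$ for which the right side is at least $\varrho^n$.

\emph{Step 3: the norm.} Define
\[
\|\eta\|_*=\max\{\varrho^{-i}\|\Gamma\eta\|:\ \Gamma\text{ a word of length }i,\ 0\le i<n\}.
\]
Then $\|\eta\|\le\|\eta\|_*\le C^n\|\eta\|\le r^{O(1)}\|\eta\|$. By Step 2, $\max_{x'}\|T(x')\eta\|_*\ge\varrho\|\eta\|_*$ for decomposable $\eta$.

A linear functional of $T(x')\eta$ is a trigonometric polynomial $Q(x')$ with frequencies in $\{-d,\dots,d\}^d$. By non-resonance, each Fourier coefficient of $Q$ is, up to a phase, a Fourier coefficient of $t\mapsto Q(x+tv)$. Hence $\max|Q|\le(2d+1)^d\max_t|Q(x+tv)|$ for every $x$. Taking a norming functional gives \textbf{S-2($d$)}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.network} and Corollary \ref{cor.froeschle}]
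Take $a_i=1$, $b_{ij}=\tau_{ij}/r$, $\ell=[2r]$ and $m=[r]$. The vector $((2d+1)^{i-1})_i$ is non-resonant and has odd entries. Apply Proposition \ref{prop.network} with $B+1$ in place of $B$, and then the Main Theorem.

The change $(x_2,y_2)\mapsto(-x_2,-y_2)$ turns the Froeschl\'e map into \eqref{network}, with $\tau_{12}=-\tau$ and forcing vector $(v_1,-v_2)$. It preserves oddness and non-resonance, so the same argument applies.
\end{proof}

\subsection{Arbitrary forcing directions}

For any $v$, including the vector $(1,\dots,1)$ of \cite{Car}, all the conclusions can be reached by an arbitrarily small change of $\psi$.

\begin{proposition}
For every trigonometric polynomial $\psi_0$ there is a trigonometric polynomial $V:\T^d\to\R$ such that, for each fixed $\tau\neq0$, the map $\psi=\psi_0+\tau\nabla V$ satisfies \textbf{S-1} and \textbf{S-2($d$)}.
\end{proposition}

\begin{proof}
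Let $n_0$ bound the degree of $t\mapsto d_{x+tv}\psi_0$. Choose $\bk_1,\dots,\bk_J\in\Z^d$ with $n_j=\bk_j\cdot v>0$ such that the matrices $\bk_j\bk_j^\top$ span the symmetric matrices. After multiplying these vectors by integers, $n_j>dn_0+n_1+\dots+n_{j-1}$. Put $V(x)=\sum_j\cos(\bk_j\cdot x)$. The Fourier coefficient of $(d_{x+tv}\psi)^\top\xi$ at frequency $n_j$ has norm $|\tau||\bk_j||\bk_j\cdot\xi|/2$. Since the $\bk_j$ span $\R^d$, \textbf{S-1} follows.

Let a $d$-plane be spanned by the columns of $\binom XY$, and consider
\[
Q(t,c_1,\dots,c_J)=\det\Big(\big(d_{x+tv}\psi_0-\tau\textstyle\sum_jc_j\bk_j\bk_j^\top\big)X-Y\Big).
\]
Graphs of symmetric matrices are dense among Lagrangian planes. So Lemma \ref{lem.lagrangian}, applied to the plane spanned by $\binom{X}{Y-d_x\psi_0X}$, shows that $Q\not\equiv0$.

The function $Q$ is affine in each $c_j$ and has degree at most $dn_0$ in $t$. Substitute $c_j=\cos(\bk_j\cdot x+n_jt)$ for $j=1,\dots,J$ in turn. At step $j$ we have a nonzero expression $Q_0+Q_1c_j$ in which $Q_0$ has degree less than $n_j$ in $t$. Comparing degrees shows that it stays nonzero. Lemma \ref{lem.transversal} now applies.
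\end{proof}

\subsection{Comparison with independent noise, and sources of the method}

Blumenthal, Xue and Yang \cite{BXYa}, extending \cite{BXY}, consider coupled standard maps with independent random perturbations. They obtain $|\chi_i|\ge\alpha\log r$ for any fixed $\alpha<1$. Their noise may be far smaller than our forcing. On the other hand, it must be absolutely continuous on the whole Grassmannian bundle, and their example with interaction of order $r$ has $d=2$. Our forcing is deterministic and one-dimensional.

Sobolev spaces of small index were used for conservative random systems by Bedrossian, Flynn and Punshon-Smith \cite{BFPS} and by DeWitt and Dolgopyat \cite{DD}; see also \cite{DDZ}. We take this idea from them. Proposition \ref{prop.average} is a quantitative one-step form, for standard-like maps, of the dual of the mean square estimate in \cite{BFPS}. The paper \cite{DD} raises the prospect of treating partially hyperbolic systems with mixed center exponents, and indicates that its spectral argument is sensitive to independence. That passage is the main step here. For quantitative mixing of a single standard map with independent noise, see \cite{LS}.

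Our admissible curves descend from those of \cite{BC,Car} and from Dolgopyat's standard pairs \cite{Dol}. We cut them using Franks' semiconjugacy \cite{Fra}, as is done for unstable leaves in \cite{UVYY}. In Proposition \ref{prop.network}, Step 1 follows Goldsheid and Margulis \cite{GM}, and the norm is a truncated Rota--Strang norm \cite{RS}.

\section{Admissible curves and their transitions}\label{sec.curves}

From now on \textbf{S-1} is assumed. Fix
\[
\alpha=\frac1{2B\sum_i|v_i|},\qquad \sigma=\frac{\alpha}{50},\qquad \ep=r^{-20B/\sigma},
\]
and write $S_t(w)=S(w+t\bar v)$ for $t\in\T$.

\subsection{Markov structure}

Let $(u,s)$ be coordinates on $\R^2$ along the unstable and stable eigenvectors of $A$. Then $A^\ell(u,s)=(\lambda u,s/\lambda)$ and $P(A^m(u,s))=\kappa u+\kappa's$. The eigenvectors have irrational slope, so for $K$ large
\begin{equation}\label{small}
|\kappa|^{-1},\ |\kappa'|,\ |\kappa/\lambda|\le\ep^2,\qquad\text{and hence}\qquad|\lambda|^{-1}\le\ep^4 .
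\end{equation}

Fix a Markov partition for $A$ by parallelograms $R_a=I_a\times J_a$ whose $2\pi\Z^2$-translates tile the plane \cite{AW}. The Markov property for $A^\ell$ reads as follows. Each $I_a$ is divided into intervals $I^j$, indexed by \emph{branches} $j\in\mathcal J_a$; we take the sets $\mathcal J_a$ disjoint. For each branch there are a symbol $b(j)$ and a lattice vector $(u_j,s_j)$ with
\[
\lambda I^j-u_j=I_{b(j)},\qquad \lambda^{-1}J_a-s_j\subset J_{b(j)} .
\]
Put $q_j=|I^j|/|I_a|$. The sum of the $q_j$ over $j\in\mathcal J_a$ with $b(j)=b$ is the $\ell$-step transition probability of a fixed finite mixing Markov chain. It converges exponentially to $\Leb(R_b)$. Increasing $K$, we get
\begin{equation}\label{basemix}
\sum_b\Big|\Leb(R_b)-\sum_{j\in\mathcal J_a,\,b(j)=b}q_j\Big|\le\ep\qquad\text{for all }a .
\end{equation}

Lift $g$ to a map $G$ of $\R^2\times N$. It is the sum of the natural lift of $f$ and a periodic term $h=(h^u,h^s,h^w)$ with $\|h\|_{\mathcal C^2}\le\delta$. The number $\delta$ defines $\mathcal U$. It is chosen last and may depend on $f$. Write $G_j=G-(u_j,s_j,0)$ and
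\[
\mathfrak u=u+\sum_{i\ge0}\lambda^{-i-1}\,h^u\circ G^i .
\]
The function $\mathfrak u-u$ is continuous, periodic and bounded by $\delta$. Also $\mathfrak u\circ G=\lambda\mathfrak u$, so $G_j$ maps $\{\mathfrak u\in I^j\}$ onto $\{\mathfrak u\in I_{b(j)}\}$.

\begin{lemma}\label{lem.level}
If two points have the same value of $\mathfrak u$, then the differences of their coordinates satisfy $|\Delta u|\le\delta(|\Delta s|+|\Delta w|)$.
\end{lemma}

\begin{proof}
Suppose the inequality fails. Then the images of the two points under $G$ satisfy
\[
|\Delta u'|\ge(|\lambda|-2)|\Delta u|,\qquad \delta(|\Delta s'|+|\Delta w'|)\le C(r+\delta|\kappa|)|\Delta u|<|\Delta u'| .
\]
By iteration $|\Delta u|$ tends to infinity. This is impossible, because the values of $\mathfrak u$ remain equal and $|\mathfrak u-u|\le\delta$.
\end{proof}

\subsection{Admissible curves}

Write tangent directions as $(1,Z)$, with $Z=(Z^s,X)\in\R\times\R^{2d}$. On $\{|Z|\le1\}$, the action of $G_j$ on points and directions is given by
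\begin{align}
u'&=\lambda u-u_j,& w'&=S(w)+(\kappa u+\kappa's)\bar v,\label{base}\\
s'&=s/\lambda-s_j,& Z'&=\big(Z^s/\lambda^2,\ (d_wS\,X+(\kappa+\kappa'Z^s)\bar v)/\lambda\big),\label{fiber}
\end{align}
up to an error of $\mathcal C^1$ norm at most $C_f\delta$.

\begin{definition}
A cylinder over $a$ is a $\mathcal C^1$ function $\zeta=(s,Z)$ of $(u,w)\in\R\times N$ such that $\dist(s,J_a)\le1$, $|Z|\le r\ep^2$ and $\|d\zeta\|\le r\ep^2$.
\end{definition}

\begin{lemma}\label{lem.graph}
For $j\in\mathcal J_a$, the above action sends the graph of a cylinder $\zeta$ over $a$ to the graph of a cylinder $\zeta^j$ over $b(j)$. Moreover $\|\zeta^j-\tilde\zeta^j\|_\infty\le\ep^2\|\zeta-\tilde\zeta\|_\infty$.
\end{lemma}

\begin{proof}
Let $\Theta_\zeta(u,w)=(u',w')$ be the map induced on the graph of $\zeta$. It differs by $O(\ep^2)$ in $\mathcal C^1$ from
\[
\Theta(u,w)=(\lambda u-u_j,\ S(w)+\kappa u\bar v).
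\]
By \eqref{small}, $\Theta^{-1}$ is $Cr$-Lipschitz. So $\Theta_\zeta$ is a diffeomorphism of $\R\times N$ with $Cr$-Lipschitz inverse.

The expressions \eqref{fiber} are $Cr|\lambda|^{-1}$-Lipschitz in all variables. Hence $\|d\zeta^j\|\le Cr^2\ep^4$. Also $|Z'|\le C\ep^2$ and $\dist(s',J_{b(j)})\le|\lambda|^{-1}+\delta$, so $\zeta^j$ is a cylinder.

Finally, $\Theta_\zeta^{-1}$ and $\Theta_{\tilde\zeta}^{-1}$ differ by at most $Cr\ep^2\|\zeta-\tilde\zeta\|_\infty$. Thus $\zeta^j$ and $\tilde\zeta^j$ differ by at most $Cr\ep^4\|\zeta-\tilde\zeta\|_\infty$.
\end{proof}

A \emph{history} of length $n\ge0$ is a sequence $\gamma=(a_0,s_0;j_1,\dots,j_n)$ with $s_0\in J_{a_0}$, $j_1\in\mathcal J_{a_0}$ and $j_{i+1}\in\mathcal J_{b(j_i)}$. Its final symbol is $a(\gamma)=b(j_n)$, or $a_0$ if $n=0$. Appending a branch $j$ gives the history $\gamma j$. Applying Lemma \ref{lem.graph} along $\gamma$ to the constant cylinder $(s_0,0)$ gives a cylinder $\zeta_\gamma=(s_\gamma,Z^s_\gamma,X_\gamma)$.

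We write $\gamma\sim_n\gamma'$ if the two histories have the same final symbol, have length at least $n$, and end with the same $n$ branches. In this case
\begin{equation}\label{memory}
\|\zeta_\gamma-\zeta_{\gamma'}\|_\infty\le C\ep^{2n}.
\end{equation}

The images under $G_{j_n}\circ\dots\circ G_{j_1}$ of the lines $\R\times\{(s_0,w_0)\}$ fill the hypersurface $\{s=s_\gamma(u,w)\}$. They are the solutions of $dw/du=X_\gamma(u,w)$. Along them, each $G_j$ expands $u$ by at least $|\lambda|/2$. By Lemma \ref{lem.level}, $\mathfrak u$ is an increasing homeomorphism from each of these curves onto $\R$. Let $c_a$ be the midpoint of $I_a$, where $a=a(\gamma)$. We give the solution $w(\cdot)$ the \emph{label} $\omega=S(w(c_a))\in N$.

\begin{definition}
The admissible curve $W_{\gamma,\omega}$ is the part of the curve with history $\gamma$ and label $\omega$ on which $\mathfrak u\in I_{a(\gamma)}$. The probability $\nu_{\gamma,\omega}$ is obtained by pushing forward the measure $du$ from the initial line, restricting it to $W_{\gamma,\omega}$ and normalizing.
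\end{definition}

We use the same notation for the projections to $M$. The map $G_j$ sends the curve with history $\gamma$ and label $\omega$ to a curve with history $\gamma j$, whose label we call $F_{\gamma,j}(\omega)$. With $p_{\gamma,j}(\omega)=\nu_{\gamma,\omega}\{\mathfrak u\in I^j\}$ we have the exact identity
\begin{equation}\label{markov}
g_*\nu_{\gamma,\omega}=\sum_{j\in\mathcal J_{a(\gamma)}}p_{\gamma,j}(\omega)\,\nu_{\gamma j,\,F_{\gamma,j}(\omega)} .
\end{equation}

\begin{proposition}\label{prop.transitions}
If $\delta$ is small, the following hold for all $\gamma\sim_n\gamma'$ and $j\in\mathcal J_{a(\gamma)}$.
\begin{enumerate}
\item For every $t\in\kappa I^j$, the map $F_{\gamma,j}\circ S_t^{-1}$ is a $\mathcal C^1$ diffeomorphism at $\mathcal C^1$ distance at most $\ep$ from the identity.
\item $\sup\dist(F_{\gamma,j},F_{\gamma',j})^\sigma\le r^{-n-10}$.
\item $\|p_{\gamma,j}-q_j\|_{\mathcal C^{2\sigma}}\le r^{-10}q_j$ and $\|p_{\gamma,j}-p_{\gamma',j}\|_\infty\le r^{-n-10}q_j$.
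\item For Lipschitz $\phi:M\to\R$, the functions $\Phi_\gamma(\omega)=\int\phi\,d\nu_{\gamma,\omega}$ satisfy
\[
\|\Phi_\gamma\|_{\mathcal C^{2\sigma}}+r^n\|\Phi_\gamma-\Phi_{\gamma'}\|_\infty\le C_f\|\phi\|_{\Lip}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a=a(\gamma)$ and $t=\kappa u_*$ with $u_*\in I^j$. The map $S^{-1}F_{\gamma,j}S$ is a composition of three maps: the flow of $X_\gamma$ from $c_a$ to $u_*$, the map $\Theta_{\zeta_\gamma}(u_*,\cdot)$, and the flow of $X_{\gamma j}$ from the resulting $u'$ to $c_{b(j)}$. Both flows run for bounded time, along fields of $\mathcal C^1$ norm $O(r\ep^2)$. So the composition is $O(r^2\ep^2)$-close in $\mathcal C^1$ to $S+t\bar v$. By the chain rule, $F_{\gamma,j}\circ S_t^{-1}$ is $O(r^5\ep^2)$-close in $\mathcal C^1$ to the identity. This proves (1).

The same decomposition, with \eqref{memory} and Gronwall's inequality, gives $\dist(F_{\gamma,j},F_{\gamma',j})\le Cr^2\ep^{2n}$. For $n\ge1$ this is at most $\ep^n$. For $n=0$, part (1) gives the bound $2\ep$. Since $\ep^\sigma\le r^{-20}$, part (2) follows.

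For the rest we compare two curves $(\gamma,\omega)$ and $(\gamma',\omega')$ in two cases. If $\gamma=\gamma'$, put $\Delta=\dist(\omega,\omega')$. If $\gamma\sim_n\gamma'$ and $\omega=\omega'$, put $\Delta=\ep^{2n}$. For $u$ within distance $1$ of $I_a$, let $\xi(u),\xi'(u)\in\mathbb P(TM)$ be the corresponding points of the two curves, with their tangent directions. Gronwall's inequality gives $\dist(\xi(u),\xi'(u))\le Cr\Delta$.

Let $\hat g$ be the action of $g$ on $\mathbb P(TM)$. Since $\|dg^{\pm1}\|\le C|\lambda|$ and $\|d^2g^{-1}\|\le Cr|\lambda|^3$, the map $\hat g^{-1}$ is $|\lambda|^5$-Lipschitz. The function $\mathcal L=\log|1+\lambda^{-1}dh^u(1,Z)|$ is $C\delta$-Lipschitz on $\{|Z|\le1\}$. The measure $\nu_{\gamma,\omega}$ is proportional to $e^{D(u)}du$, where
\[
D(u)=\sum_{i=1}^{\operatorname{length}(\gamma)}\big(\mathcal L(\hat g^{-i}\xi(c_a))-\mathcal L(\hat g^{-i}\xi(u))\big).
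\]
The two points in the $i$-th term lie on one curve of an earlier cylinder, at distance $O((2/|\lambda|)^i)$. So this term is $O(\delta(2/|\lambda|)^i)$, and $|D|\le C\delta$. When both histories have length at least $i$, their $i$-th terms differ by at most
\[
C\delta\min\{(2/|\lambda|)^i,\ r\Delta|\lambda|^{5i}\}\le C\delta\,2^{-i}(r\Delta)^{1/10}.
\]
In the second case, the terms with $i>n$ add up to $O(\delta\Delta)$. In both cases, therefore, $|D-D'|\le C_f\delta\Delta^{1/10}$.

For $\theta\in I_a$, the point of either curve at which $\mathfrak u=\theta$ has $u$-coordinate within $\delta$ of $\theta$. By Lemma \ref{lem.level}, these two coordinates differ by at most $C_f\delta\Delta$. Now $p_{\gamma,j}(\omega)$ is a ratio of integrals of $e^D$ between such points. Hence
\[
|p_{\gamma,j}(\omega)-q_j|\le C_f\delta,\qquad |p_{\gamma,j}(\omega)-p_{\gamma',j}(\omega')|\le C_f\delta\Delta^{1/10}.
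\]
In the same way $|\Phi_\gamma(\omega)-\Phi_{\gamma'}(\omega')|\le C_f\|\phi\|_{\Lip}\Delta^{1/10}$. Since $2\sigma<1/10$ and $\ep^{1/5}\le r^{-1}$, parts (3) and (4) follow for small $\delta$.
\end{proof}

In particular $p_{\gamma,j}\le2q_j$, $\|dF_{\gamma,j}\|\le Cr$, and the Jacobian of $F_{\gamma,j}$ lies in $[\frac12,2]$.

\subsection{The Markov chain}\label{ssec.chain}

The map $(u,s,w)\mapsto(\mathfrak u,s,w)$ is a homeomorphism that commutes with lattice translations. So the sets $\{\mathfrak u\in I_a,\ s\in J_a\}$ project to a partition of $M$ modulo null sets. By Fubini's theorem, $\Leb=\int\nu_{\gamma,\omega}\,d\mathbf m(\gamma,\omega)$. Here $\mathbf m$ is carried by histories of length zero, and it has bounded density with respect to $ds_0\,d\omega$ for each symbol.

Almost every $p\in M$ thus has an initial state $\Xi_0=(\gamma_0,\omega_0)$. Following the branches that its orbit visits gives states $\Xi_n=(\gamma_n,\omega_n)$ with $g^n(p)\in W_{\Xi_n}$. By \eqref{markov}, under $\Leb$ these form a Markov chain with transition operator
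\[
(\cP\Phi)_\gamma=\sum_{j\in\mathcal J_{a(\gamma)}}p_{\gamma,j}\cdot\Phi_{\gamma j}\circ F_{\gamma,j},\qquad\text{where }\Phi_\gamma=\Phi(\gamma,\cdot).
\]
Let $\mathcal F_n$ be the $\sigma$-algebra generated by $\Xi_0,\dots,\Xi_n$. Given $\mathcal F_n$, the law of $g^n(p)$ is $\nu_{\Xi_n}$. For $0\le i\le n$, the image under $g^i$ of an atom of $\mathcal F_n$ has diameter at most $C(2/|\lambda|)^{n-i}$.

\section{Exponential mixing}\label{sec.mixing}

\subsection{Averaging over the forcing}

For $\phi(x,y)=\sum\hat\phi(\bk,\bl)e^{i(\bk\cdot x+\bl\cdot y)}$ define
\[
[\phi]^2=\sum_{(\bk,\bl)\neq0}\big(r^{-1}|\bk|^2+|\bl|^2\big)^{\sigma}\,|\hat\phi(\bk,\bl)|^2 .
\]
In the next estimate the function is allowed to depend arbitrarily on $t$. This freedom is what replaces independence of the forcing.

\begin{proposition}\label{prop.average}
For every bounded measurable family $(\phi_t)_{t\in\T}$ in $H^\sigma(N)$,
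\[
\Big[\int\phi_t\circ S_t\,dt\Big]\le Cr^{-\sigma/4}\sup_t\,[\phi_t].
\]
\end{proposition}

\begin{proof}
Write $\phi_t(x,y)=\sum_{\bk}e^{i\bk\cdot x}\phi_{t,\bk}(y)$. The term of index $\bk$ contributes $e^{-i\bk\cdot y}U(x)$ to the integral, where
\[
U=\int E_t\varphi_t\,dt,\qquad E_t(x)=e^{i\bk\cdot(2(x+tv)+r\psi(x+tv))},\qquad \varphi_t(x)=\phi_{t,\bk}(x+tv).
\]
Different values of $\bk$ give orthogonal contributions. So it suffices to fix $\bk$ and prove
\begin{equation}\label{goal}
\sum_{\bl}\big(r^{-1}|\bl|^2+|\bk|^2\big)^\sigma|\hat U(\bl)|^2\le Cr^{-\sigma/2}\cE^2,
\end{equation}
where
\[
\cE^2=\int\sum_{\bl}\big(r^{-1}|\bk|^2+|\bl|^2\big)^\sigma|\hat\varphi_t(\bl)|^2\,dt .
\]
For $\bk=0$ this follows from the Cauchy--Schwarz inequality.

For $\bk\ne0$ put $R=r|\bk|$, $L=r^{-1/4}R$, and $\|U\|_{(\theta)}^2=\sum_{\bl}(R^2+|\bl|^2)^\theta|\hat U(\bl)|^2$. The left side of \eqref{goal} is at most $r^{-\sigma}\|U\|_{(\sigma)}^2$, so we must show that $\|U\|_{(\sigma)}\le Cr^{\sigma/4}\cE$. Since $|E_t|=1$ and $|\nabla E_t|\le CR$, multiplication by $E_t$ has norm at most $C$ for $\theta=0$ and $\theta=1$. By interpolation the same holds for $\theta=\sigma$.

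Let $\Pi$ be the projection onto the frequencies $|\bl|\le L$. Split $U=U^++U^-$, with $U^-=\int E_t\,\Pi\varphi_t\,dt$. For $|\bl|>L$ we have $R^2+|\bl|^2\le2r^{1/2}|\bl|^2$. Therefore
\[
\|U^+\|_{(\sigma)}\le Cr^{\sigma/4}\cE .
\]

To treat $U^-$ we claim that
\begin{equation}\label{orth}
\int\|\Pi(\overline{E_t}V)\|_2^2\,dt\le Cr^{-\alpha/8}\|V\|_2^2\qquad\text{for all }V\in L^2(\T^d).
\end{equation}
Let $\langle\cdot,\cdot\rangle_x$ be the normalized $L^2$ product on the cube $x+[-1/L,1/L]^d$. Averaging over this cube is the Fourier multiplier $\prod_i\frac{\sin(\bl_i/L)}{\bl_i/L}$, which is at least $c$ for $|\bl|\le L$. Hence
\begin{equation}\label{cubes}
\|\Pi(\overline{E_t}V)\|_2^2\le C\int|\langle V,E_t\rangle_x|^2\,dx .
\end{equation}
Fix $x$ and $t$, and put $Q(t')=(d_{x+tv}\psi-d_{x+t'v}\psi)^\top\bk/|\bk|$. On the cube, the phase of $E_t\overline{E_{t'}}$ is an affine function with gradient $R\,Q(t')$, up to an error $CR/L^2\le Cr^{-1/2}$. Thus
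\[
|\langle E_t,E_{t'}\rangle_x|\le Cr^{-1/2}+\frac{Cr^{-1/4}}{|Q(t')|}.
\]
The trigonometric polynomial $Q$ has degree at most $1/(2\alpha)$, and $\max|Q|\ge1/(2B)$ by \textbf{S-1}. By Lemma \ref{lem.remez}, applied to a component of $Q$, the set $\{|Q|\le r^{-1/8}\}$ has measure at most $Cr^{-\alpha/8}$. On that set we use the trivial bound $1$. This gives
\[
\sup_t\int|\langle E_t,E_{t'}\rangle_x|\,dt'\le Cr^{-\alpha/8}.
\]
Schur's test for this Gram kernel yields $\int|\langle V,E_t\rangle_x|^2dt\le Cr^{-\alpha/8}\langle V,V\rangle_x$. Integrating in $x$ and using \eqref{cubes} proves \eqref{orth}.

Put $\cE_0^2=\int\|\varphi_t\|_2^2\,dt$, so that $R^\sigma\cE_0\le r^{3\sigma/2}\cE$. By duality, \eqref{orth} gives $\|U^-\|_{(0)}\le Cr^{-\alpha/16}\cE_0$. Also $\|U^-\|_{(1)}\le CR\,\cE_0$. By H\"older's inequality and the choice $\sigma=\alpha/50$,
\[
\|U^-\|_{(\sigma)}\le Cr^{3\sigma/2-\alpha(1-\sigma)/16}\cE\le C\cE .\qedhere
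\]
\end{proof}

\subsection{Contraction of the transition operator}

For a bounded measurable real function $\Phi$ of the state, define
\begin{gather*}
\sfa(\Phi)=\sup_\gamma\,[\Phi_\gamma],\qquad
\sfb(\Phi)=\sup_{n\geq0}\ \sup_{\gamma\sim_n\gamma'}r^n\|\Phi_\gamma-\Phi_{\gamma'}\|_2,\\
\sfc(\Phi)=\min_{z\in\R}\ \sup_\gamma\|\Phi_\gamma-z\|_2 .
\end{gather*}
These measure regularity in the label, dependence on the remote past, and distance to the constants.

\begin{proposition}\label{prop.contraction}
The operator $\cP$ contracts the seminorm $\sfa+\sfb+r^{-2}\sfc$ by the factor $r^{-\sigma/5}$.
\end{proposition}

\begin{proof}
Write $\sfa,\sfb,\sfc$ for the values at $\Phi$. Since $\cP1=1$, we may assume $\sup_\gamma\|\Phi_\gamma\|_2=\sfc$. Fix $\gamma$, put $a=a(\gamma)$, and abbreviate $p_j=p_{\gamma,j}$ and $F_j=F_{\gamma,j}$. We use Proposition \ref{prop.transitions} and Lemma \ref{lem.sobolev} throughout.

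\emph{Regularity.} For $u\in I^j$ let $\tilde\phi_u=\Phi_{\gamma j}\circ F_j\circ S_{\kappa u}^{-1}$. Then $[\tilde\phi_u]\le2\sfa$, and
\[
\sum_jq_j\,\Phi_{\gamma j}\circ F_j=\frac1{|I_a|}\int_{I_a}\tilde\phi_u\circ S_{\kappa u}\,du=\int_\T\phi_t\circ S_t\,dt,
\qquad \phi_t=\frac{2\pi}{|\kappa||I_a|}\sum_{u\in I_a:\ \kappa u\equiv t}\tilde\phi_u .
\]
Here $[\phi_t]\le4\sfa$, so Proposition \ref{prop.average} bounds the seminorm of this sum by $Cr^{-\sigma/4}\sfa$. The remainder is $\sum_j(p_j-q_j)\Phi_{\gamma j}\circ F_j$, to which we apply Lemma \ref{lem.sobolev}(2). We obtain
\begin{equation}\label{ineqa}
\sfa(\cP\Phi)\le Cr^{-\sigma/4}\sfa+Cr^{-9}(\sfa+\sfc).
\end{equation}

\emph{Dependence on the past.} Let $\gamma'\sim_n\gamma$, with transition data $p_j',F_j'$. Then $\gamma j\sim_{n+1}\gamma'j$, and $(\cP\Phi)_\gamma-(\cP\Phi)_{\gamma'}$ is the sum over $j$ of
\[
p_j\,(\Phi_{\gamma j}-\Phi_{\gamma'j})\circ F_j+p_j\,(\Phi_{\gamma'j}\circ F_j-\Phi_{\gamma'j}\circ F_j')+(p_j-p_j')\,\Phi_{\gamma'j}\circ F_j' .
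\]
The three terms have $L^2$ norms at most $4q_jr^{-n-1}\sfb$, $Cq_jr^{-n-9}\sfa$ and $2q_jr^{-n-10}\sfc$. Hence
\begin{equation}\label{ineqb}
\sfb(\cP\Phi)\le4r^{-1}\sfb+Cr^{-9}(\sfa+\sfc).
\end{equation}

\emph{Distance to the constants.} For each symbol $b$ choose a history $\gamma_b$ ending at $b$, and let $z_b=\int\Phi_{\gamma_b}$. Then $|z_b|\le\sfc$ and $\|\Phi_{\gamma j}-z_{b(j)}\|_2\le\sfb+r\sfa$. So
\[
\Big\|(\cP\Phi)_\gamma-\sum_jq_jz_{b(j)}\Big\|_2\le4(\sfb+r\sfa)+r^{-10}\sfc .
\]
By \eqref{basemix}, $\sum_jq_jz_{b(j)}$ is within $\ep\,\sfc$ of $\sum_b\Leb(R_b)z_b$, which does not depend on $\gamma$. Therefore
\begin{equation}\label{ineqc}
\sfc(\cP\Phi)\le4(\sfb+r\sfa)+2r^{-10}\sfc .
\end{equation}

Adding \eqref{ineqa}, \eqref{ineqb} and $r^{-2}$ times \eqref{ineqc} gives contraction by $Cr^{-\sigma/4}\le r^{-\sigma/5}$.
\end{proof}

\subsection{Proof of part (a)}

Put $\theta=r^{-\sigma/5}$ and $\|\Phi\|=\sfa(\Phi)+\sfb(\Phi)+\sup_\gamma\|\Phi_\gamma\|_2$. Let $z_n$ attain the minimum in $\sfc(\cP^n\Phi)$. Then $|z_0|\le2\|\Phi\|$ and $|z_{n+1}-z_n|\le4\sfc(\cP^n\Phi)+\sfc(\cP^{n+1}\Phi)$. By Proposition \ref{prop.contraction}, $z_n$ converges to a number $z(\Phi)$, and
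\begin{equation}\label{gap}
|z(\Phi)|\le C_f\|\Phi\|,\qquad\|\cP^n\Phi-z(\Phi)\|\le C_f\theta^n\|\Phi\| .
\end{equation}
By Lemma \ref{lem.sobolev}(4), $\big\||\Phi|\big\|\le C_f\|\Phi\|$. Since $\mathbf m$ has bounded density, it follows that
\begin{equation}\label{absolute}
\int|\Phi(\Xi_i)|\,d\Leb=\int\cP^i|\Phi|\,d\mathbf m\le C_f\|\Phi\|\qquad\text{for all }i\ge0 .
\end{equation}

Let $\phi$ be Lipschitz and $\Phi(\gamma,\omega)=\int\phi\,d\nu_{\gamma,\omega}$. Proposition \ref{prop.transitions}(4) gives $\|\Phi\|\le C_f\|\phi\|_{\Lip}$. Hence $\int\phi\circ g^n\,d\Leb=\int\cP^n\Phi\,d\mathbf m$ converges to $z(\Phi)$. So $g^n_*\Leb$ converges to an invariant probability $\mu_g$, and $\int\phi\,d\mu_g=z(\Phi)$.

Suppose now that $\int\phi\,d\mu_g=0$, and write $n=n_1+n_2$ with $n_1=[n/2]$. By Subsection \ref{ssec.chain}, $\tilde\phi\circ g^i$ is within $C(2/|\lambda|)^{n_1}\|\tilde\phi\|_{\Lip}$ of its conditional expectation given $\mathcal F_{i+n_1}$. The conditional expectation of $\phi\circ g^{i+n}$ is $(\cP^{n_2}\Phi)(\Xi_{i+n_1})$. Thus \eqref{gap} and \eqref{absolute} give, uniformly in $i$,
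\begin{equation}\label{correlation}
\Big|\int\tilde\phi\circ g^i\cdot\phi\circ g^{i+n}\,d\Leb\Big|\le C_f\,\theta^{n/2}\|\phi\|_{\Lip}\|\tilde\phi\|_{\Lip}.
\end{equation}
Letting $i\to\infty$ proves the mixing estimate with $c=\sigma/10$.

Taking $\tilde\phi=\phi$ in \eqref{correlation}, we see that $\frac1n\sum_{i<n}\phi\circ g^i$ has squared $L^2(\Leb)$ norm at most $C_f\|\phi\|^2_{\Lip}/n$. So these averages tend to zero almost everywhere along the squares. As $\phi$ is bounded, they do so along all integers. Using a countable dense set of functions, we conclude that the basin of $\mu_g$ has full Lebesgue measure.

In particular, any invariant smooth probability equals $\mu_g$. The last assertion then follows from the theorem of Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH}: a $\mathcal C^{1+\alpha}$ diffeomorphism of a compact manifold that preserves a smooth measure and is exponentially mixing for it is Bernoulli. \qed

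\section{Size of the center exponents}\label{sec.exponents}

Assume \textbf{S-2($k$)}. We first estimate the growth of $k$-planes in the space of labels.

\begin{lemma}\label{lem.drift}
For every state $(\gamma,\omega)$ and every nonzero decomposable $k$-vector $\eta$,
\[
\sum_jp_{\gamma,j}(\omega)\log\frac{\|d_\omega F_{\gamma,j}\,\eta\|_*}{\|\eta\|_*}\ge k\log r-C .
\]
\end{lemma}

\begin{proof}
Let $\omega=(x,y)$, $a=a(\gamma)$ and $\|\eta\|_*=1$. Put $\beta(t)=\log\|T(x+tv)\eta\|_*$, so that $|\beta|\le C\log r$. Choose a functional of norm one that norms $T(x+tv)\eta$ at a maximizing $t$. Its value on $T(x+tv)\eta$ is a trigonometric polynomial in $t$ of bounded degree, with maximum at least $r^k/B$. Lemma \ref{lem.remez} gives $\int\beta\,dt\ge k\log r-C$.

Since $d_\omega S_t=T(x+tv)$ and $r^{2B}\ep$ is small, Proposition \ref{prop.transitions}(1) shows that
\[
\log\|d_\omega F_{\gamma,j}\,\eta\|_*\ge\beta(\kappa u)-1\qquad\text{for all }u\in I^j.
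\]
Choose $j$ with probability $p_{\gamma,j}(\omega)$, and then $u$ uniformly in $I^j$. By Proposition \ref{prop.transitions}(3) and \eqref{small}, the point $\kappa u\in\T$ has density $1+O(r^{-10})$. So the sum in the statement is at least $\int\beta\,dt-1-Cr^{-10}\log r$.
\end{proof}

\begin{proof}[Proof of part (b)]
Parametrize the hypersurface of a history by $u$ and the label. For $u$ within distance $1$ of $I_a$, this parametrization and its inverse have derivatives bounded by $Cr$. In these coordinates $G_{j_n}\circ\dots\circ G_{j_1}$ has the triangular form
\[
(u,\omega)\mapsto\big(u'(u,\omega),F^{(n)}(\omega)\big),\qquad|\partial_uu'|\ge(|\lambda|/2)^n,
\]
where $F^{(n)}$ is the composition of the corresponding label maps. Apply this to $\partial_u\wedge\eta$, for a fixed unit decomposable $k$-vector $\eta$. For almost every $p$ we get
\begin{equation}\label{triangular}
\log\|\Lambda^{k+1}d_pg^n\|\ge n\log(|\lambda|/2)+\log\|d_{\omega_0}F^{(n)}\eta\|-C_f .
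\end{equation}
Use Lemma \ref{lem.drift} conditionally on $\mathcal F_0,\dots,\mathcal F_{n-1}$ in turn. It gives
\[
\int\log\|\Lambda^{k+1}dg^n\|\,d\Leb\ge n(\log|\lambda|+k\log r-C)-C_f .
\]
By subadditivity, the integral at time $nn'$ is at most $\sum_{i<n'}\int\log\|\Lambda^{k+1}dg^n\|\,d(g^{ni}_*\Leb)$. Divide by $nn'$ and let $n'\to\infty$, using $g^i_*\Leb\to\mu_g$. Then let $n\to\infty$. Writing $\chi^u$ and $\chi^s$ for the largest and smallest exponents of $\mu_g$, we obtain
\begin{equation}\label{lower}
\chi^u+\chi_1+\dots+\chi_k\ge\log|\lambda|+k\log r-C .
\end{equation}
Inequality \eqref{triangular} is also valid with $0$ or $2d$ in place of $k$. Since the label maps have Jacobian at least $1/2$, the same argument gives
\begin{equation}\label{lower2}
\chi^u\ge\log|\lambda|-C,\qquad\chi^u+\chi_1+\dots+\chi_{2d}\ge\log|\lambda|-C .
\end{equation}

By \eqref{small}, each of the matrices $dg$ and $dg^{-1}$ has one column of norm $O(|\lambda|)$, and all its other columns have norm $O(r)$. Hence
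\begin{equation}\label{upper}
\|dg^{\pm1}\|\le C|\lambda|,\qquad\|\Lambda^2dg^{\pm1}\|\le C|\lambda|r .
\end{equation}
With \eqref{lower2} this yields $\chi^u=\log|\lambda|+O(1)$ and $\chi_1\le\log r+C$. Now \eqref{lower} forces $\chi_i=\log r+O(1)$ for each $i\le k$.

The sum of all the exponents is $O(1)$, because $g$ is close to a conservative map. So \eqref{lower2} and \eqref{upper} give $\chi^s=-\log|\lambda|+O(1)$, and then $\chi_{2d}\ge-\log r-C$. If $k=d$, we also have $\chi_{d+1}+\dots+\chi_{2d}=-d\log r+O(1)$. Each of these $d$ exponents therefore equals $-\log r+O(1)$.
\end{proof}

\appendix
\section{Three elementary lemmas}

\begin{lemma}\label{lem.remez}
Let $Q\ne0$ be a trigonometric polynomial on $\T$ of degree at most $n$, where $n\ge1$. Then, for $0<\rho<1$,
\[
\Leb\{|Q|\le\rho\max|Q|\}\le C_n\rho^{1/(2n)},\qquad\int\log|Q|\,dt\ge\log\max|Q|-C_n .
\]
\end{lemma}

\begin{proof}
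Factor $|Q(t)|=Q_0\prod_j|e^{it}-z_j|/(1+|z_j|)$, with at most $2n$ factors. Each factor is at most $1$, so $\max|Q|\le Q_0$. On the set in question some factor is at most $\rho^{1/(2n)}$. For each factor this happens on a set of measure $O(\rho^{1/(2n)})$. Integrating the first bound gives the second.
\end{proof}

\begin{lemma}\label{lem.lagrangian}
Every $d$-plane $E$ in symplectic $\R^{2d}$ has a Lagrangian complement.
\end{lemma}

\begin{proof}
Write $E=E_0\oplus E_1$, where $E_0$ is the kernel of the form on $E$ and $E_1$ is symplectic. In the symplectic orthogonal of $E_1$, choose an isotropic space $E_0'$ dual to $E_0$. Let $E_1'$ be the symplectic orthogonal of $E_0\oplus E_0'\oplus E_1$. Then $\dim E_1'=\dim E_1$. Take the sum of $E_0'$ and the graph of an anti-symplectic isomorphism $E_1'\to E_1$.
\end{proof}

\begin{lemma}\label{lem.sobolev}
Let $H,F,F'$ be $\mathcal C^1$ diffeomorphisms of $N$ with Jacobians in $[\frac12,2]$, $\|dH-I\|\le1/r$ and $\|dF\|\le Cr$. For $\phi\in H^\sigma(N)$ and $\rho\in\mathcal C^{2\sigma}(N)$:
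\begin{enumerate}
\item $[\phi\circ H]\le2[\phi]$.
\item $[\rho\cdot\phi\circ F]\le Cr\|\rho\|_{\mathcal C^{2\sigma}}([\phi]+\|\phi\|_2)$.
\item $\|\phi\circ F-\phi\circ F'\|_2\le Cr\,\Delta^\sigma[\phi]$, if $\Delta=\sup\dist(F,F')\le1$.
\item $\|\phi-\int\phi\|_2\le r[\phi]$ and $[\,|\phi|\,]\le Cr[\phi]$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\sigma$ is replaced by $0$ or by $1$, then (1) follows from a change of variables and the chain rule. Interpolation between weighted $\ell^2$ spaces, for functions modulo constants, gives (1).

The usual seminorm $|\phi|_\sigma$ satisfies $[\phi]\le|\phi|_\sigma\le r^{\sigma/2}[\phi]$. Its square is comparable to
\[
\iint\frac{|\phi(w)-\phi(w')|^2}{\dist(w,w')^{2d+2\sigma}}\,dw\,dw' .
\]
These facts give (4), and show that multiplication by $\rho$ has norm at most $C\|\rho\|_{\mathcal C^{2\sigma}}$ on $H^\sigma$. By interpolation, composition with $F$ has norm at most $Cr^\sigma$ on $H^\sigma$. This proves (2).

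For (3), average the inequality
\[
|\phi(Fw)-\phi(F'w)|^2\le2|\phi(Fw)-\phi(z)|^2+2|\phi(F'w)-\phi(z)|^2
\]
over $z$ in the ball of radius $\Delta$ about $Fw$. Integrate in $w$ and change variables in each term. The result is at most
\[
C\Delta^{-2d}\iint_{\dist(w,z)\le2\Delta}|\phi(w)-\phi(z)|^2\,dw\,dz\le C\Delta^{2\sigma}|\phi|_\sigma^2 .\qedhere
\]
\end{proof}

\end{document}
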